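\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\theoremstyle{definition}
\newtheorem{context}{\indent}
\numberwithin{equation}{context}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
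\newcommand{\End}{\mathrm{End}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ff}{\mathrm{f}}

\title{\normalsize\bf ON ENDOMORPHISM ALGEBRAS OF GELFAND--GRAEV REPRESENTATIONS OF TAME $p$-ADIC GROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-15mm}

\begin{abstract}
\noindent Let $G$ be a tamely ramified quasi-split reductive group over a nonarchimedean local field whose residue characteristic $p$ is odd and prime to the order of the Weyl group. We construct a homomorphism from the ring of functions on the stack of Langlands parameters to the Bernstein centre of $G$ over $\Zb[1/p]$, and prove that it identifies that ring with the endomorphism ring of a Gelfand--Graev representation. The result covers all depths, and no prime other than $p$ is inverted.
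\end{abstract}

\begin{context}\label{s-intro}
{\bf Introduction.}\;--- Fix a nonarchimedean local field $F$ with residue field $\mathbb{F}_q$ of characteristic $p$, put $\Lambda=\Zb[\frac1p]$, and fix $\sqrt q\in\Lambda$. Consider a quasi-split connected reductive group $G$ over $F$, the unipotent radical $U$ of a Borel subgroup, and a nondegenerate character $\psi:U(F)\to\Lambda^\times$. Compact induction gives the Gelfand--Graev representation
\[\Gamma_G:=\ind_{U(F)}^{G(F)}\psi .\]
We are interested in three $\Lambda$-algebras. The first is $\sE_G:=\End(\Gamma_G)$. The second is the centre $\sZ_G$ of the category of smooth $\Lambda G(F)$-modules. The third is
\[\sR_G:=\cO\big(Z^1(W_F^0,\hat G)\big)^{\hat G},\]
the ring of functions on the stack of Langlands parameters of \cite{DHKM1}. The conjecture of {\it local Langlands in families} \cite{DHKM3} asks for a homomorphism $\sR_G\to\sZ_G$ which interpolates the semisimple Langlands correspondence and induces an isomorphism $\sR_G\simeq\sE_G$.

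Call a connected reductive group over $F$ {\it tame} if it splits over a tamely ramified extension and $p$ is odd and prime to the order of its absolute Weyl group. We prove the following.

{\bf Main theorem.} {\it Let $G$ be quasi-split and tame. There is a homomorphism of $\Lambda$-algebras $\sR_G\to\sZ_G$, given by (\ref{the-map}) below, such that for every $\psi$ the composite
\[\sR_G\longrightarrow\sZ_G\longrightarrow\sE_G\]
is an isomorphism.}

Dat and Fintzen \cite{DF} split the category of smooth modules into blocks $\Rep^{\phi,I}(G)$, where $\phi$ is a wild inertia parameter. Each block is equivalent to the depth zero category of a twisted Levi subgroup $G_{\phi,I}$. Let $\sR_\phi$ be the factor of $\sR_G$ attached to $\phi$, and let a superscript $0$ denote the tame, or depth zero, factor. On the block $(\phi,I)$ our homomorphism is
\begin{equation}\label{the-map}
\sR_\phi\simeq\sR^0_{G_{\phi,I}}\xrightarrow{\;\FS\;}\sZ^0_{G_{\phi,I}}\simeq\text{centre of }\Rep^{\phi,I}(G),
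\end{equation}
where $\FS$ is the Fargues--Scholze homomorphism. So a supercuspidal representation obtained by the twisted Yu construction from a depth zero representation $\pi^0$ is sent to the parameter of $\pi^0$, pushed forward to ${}^LG$.

The first isomorphism in (\ref{the-map}) depends on the choice of an extension of $\phi$, and the theorem holds for every choice. We do not prove that these choices can be made compatible with parabolic induction, nor that they give the Fargues--Scholze homomorphism of $G$ in positive depth. Corollary 2 shows that, for the latter homomorphism, only a question in characteristic zero remains.

For $\mathrm{GL}_n$ and all $p$, the conjecture goes back to Emerton--Helm \cite{EH} and is a theorem of Helm--Moss \cite{HM}. For symplectic, unitary and odd orthogonal groups, it is proved in \cite{DHKM3} after inverting an integer depending on $G$. For unramified groups, Zhu's categorical equivalence \cite{Zhu} treats tame parameters over $\Qb_\ell$ and, with restrictions on $\ell$, unipotent parameters over $\overline{\mathbb{F}}_\ell$. Generic blocks in characteristic zero are studied in \cite{HSX}. The main theorem applies to groups of every type, ramified or not, in every depth and at every prime $\ell\neq p$. On the way we prove that the equivalences of \cite{DF} are compatible with Gelfand--Graev representations (Section \ref{s-reduction}), a question left open there.

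{\bf Two consequences.} In both, $G$ is quasi-split and tame, and $\ell\neq p$ is a prime. We fix a homomorphism $\Lambda\to\Zb_\ell$.

{\bf Corollary 1.} {\it The irreducible quotients of $\overline{\mathbb{F}}_\ell\Gamma_G$ are in bijection with the conjugacy classes of semisimple Langlands parameters for $G$ over $\overline{\mathbb{F}}_\ell$.}

{\bf Corollary 2.} {\it Suppose that $\pi_1(\hat G)$ has no $\ell$-torsion, and let $r\geq0$. If the Fargues--Scholze homomorphism between the depth $\leq r$ factors of $\sR_G$ and $\sE_G$ is an isomorphism over $\Qb_\ell$, then it is an isomorphism over $\Zb_\ell$.}

{\bf On the proof of the main theorem.} The first half reduces to depth zero. Following Rodier \cite{Ro}, we approximate $\psi$ by characters of compact open subgroups attached to points on a ray in the building. As the point moves back along the ray, the induced module splits into pieces indexed by a Kostant slice (Section \ref{s-kostant}). Each piece continues along a ray in the building of a twisted Levi subgroup (Section \ref{s-descent}). The process ends with exactly one depth zero piece for each wild inertia parameter (Section \ref{s-reduction}). Kostant sections were used to detect genericity of toral supercuspidals in \cite{DR}, and their relation with Moy--Prasad filtrations is studied in \cite{AFV}.

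The second half treats depth zero, after a reduction to groups whose centre is an induced torus (Section \ref{s-central}). We filter $\sR^0_G$ by the degree in Frobenius (Section \ref{s-leading}). The leading term of an endomorphism is then an endomorphism of a Gelfand--Graev representation of a {\it finite} reductive group, where the self-duality argument of Li \cite{Li} and Li--Shotton \cite{LS} applies (Section \ref{s-induced}). Their hypothesis on bad primes is not needed, because one inclusion of lattices is supplied by \cite{FS}; see \cite{Et} for another geometric approach to the finite case. Finally, every integral leading term is attained by a function on the parameter stack (Section \ref{s-transfer}). The functions we use are analogues of Hall--Littlewood polynomials, in their classical realisation on the Grothendieck--Springer resolution.
\end{context}

\begin{context}\label{s-prelim}
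{\bf Preliminaries.}\;--- All reductive groups and twisted Levi subgroups below are tame. We write $W_G$ for the absolute Weyl group, $F^t$ for the maximal tame extension of $F$, and $\Gal$ for $\Gal(F^t/F)$. We normalise $\val(F^\times)=\mathbb{Z}$, and use freely that buildings, Moy--Prasad filtrations and their quotients satisfy tame descent. In inductions we write $G$ for $G(F)$. The $\chi$-eigenspace of a group $A$ in a module $V$ is $V^{A,\chi}$.

{\bf Projective modules.} For projective smooth modules $P$ and $P'$, write $P\approx P'$ if $\Hom(P,V)$ and $\Hom(P',V)$ vanish for the same smooth modules $V$. In that case the images of maps $P\to P'$ generate $P'$, so $P'$ is a summand of a direct sum of copies of $P$, and conversely. Hence $\End(P)$ and $\End(P')$ have the same centre, compatibly with the action of $\sZ_G$.

We shall obtain such relations from the following standard lemma.

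{\bf Lemma.} {\it Let $A'\subset A$ be open pro-$p$ subgroups of a locally profinite group, $C$ a subgroup, and $\chi$ a smooth character of $A$. Suppose that $[A,A]$ and $[C,A]$ lie in $A'$, that $[C,A']\subset\ker\chi$, and that for each $a\in A\smallsetminus A'$ some $c\in C$ has $\chi([c,a])\neq1$. Then $V^{A',\chi}=\sum_{c\in C}cV^{A,\chi}$ for every smooth module $V$.}

{\it Proof.} The space $V^{A',\chi}$ is the sum of the $V^{A,\chi\xi}$, for $\xi$ a character of the abelian $p$-group $A/A'$. The map $c\mapsto{}^c\chi\cdot\chi^{-1}$ is a homomorphism from $C$ to the group of such $\xi$. Its image separates the points of $A/A'$, so it is onto.\qed

{\bf Whittaker data.} Fix a character of $F$ trivial on the maximal ideal but not on $\cO_F$. Identify $\mathfrak{g}$ with its dual by an invariant form compatible with the Moy--Prasad filtrations \cite[Prop.\;4.1]{AR}, and restrict this form to twisted Levi subgroups. For $s>0$, each $Y\in\mathfrak{g}_{y,-s}/\mathfrak{g}_{y,(-s)+}$ then defines a character $\chi_Y$ of $G_{y,s}/G_{y,s+}$.

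A {\it Whittaker datum} consists of a Borel pair $(T,B=TU)$ over $F$ and an element $e\in\mathfrak{g}(F)$ which is a sum of nonzero root vectors, one for the negative of each absolute simple root. Pairing with $e$ defines a nondegenerate character $\psi$ of $U(F)$, and all such characters arise in this way. The datum pins $G$ over a splitting field, and so gives a point $x$ in the apartment of $T$. Let $y(s)$ be the translate of $x$ by $s\rho^\vee$, so that a vector of valuation $v$ in a root space of height $k$ has depth $v+ks$ at $y(s)$. Up to central translations, $y(s)$ is the only point of the apartment at which every component of $e$ has depth $-s$. Extending $\psi$ trivially on $G_{x,0+}$, we put
\[\Gamma^0_G:=\ind_{U_{x,0}G_{x,0+}}^G\psi,\qquad\sE^0_G:=\End(\Gamma_G^0).\]

{\bf Tame parameters.} The tame quotient of $W_F^0$ is generated by $\sigma$ and $\Fr$, with $\Fr\,\sigma\,\Fr^{-1}=\sigma^q$. Thus $\sR_G^0=\cO(\mathscr{X}_G)^{\hat G}$, where
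\[\mathscr{X}_G=\{(\Sigma,\Phi)\in\hat G\sigma\times\hat G\,\Fr:\Phi\Sigma\Phi^{-1}=\Sigma^q\}.\]
This scheme is flat over $\Lambda$ and reduced \cite[Sec.\;2]{DHKM1}.

{\bf Results used.} We rely on three groups of results.

(A) \cite[Thms.\;2.2, 4.3]{BH}. The ring $\End(\Qb\Gamma_G)$ is the product of the centres of the Bernstein blocks in which $\Qb\Gamma_G$ has a nonzero component. In particular $\sE_G$ is commutative. If $M$ is a standard Levi subgroup and $\bar P$ is the corresponding opposite parabolic, the open cell gives an isomorphism from $\Gamma_M$ to the Jacquet module $r_{\bar P}\Gamma_G$. This is proved in characteristic zero, and holds over $\Lambda$ because the cokernel is torsion-free.

(B) \cite[Sec.\;1]{DF}. A {\it wild parameter} is a conjugacy class of homomorphisms $\phi:P_F\to\hat G(\Qb)$ which extend to Langlands parameters. Its centraliser is a Levi subgroup, dual to a quasi-split group $G_\phi$. The category of smooth $\Lambda G(F)$-modules is a product of blocks $\Rep^{\phi,I}(G)$. Here $I$ is a conjugacy class of rational embeddings into $G$ of the connected centre of $G_\phi$; the centraliser $L=G_{\phi,I}$ of such an embedding is an inner form of $G_\phi$. There is an equivalence $\mathcal{I}_{\phi,I}$ from the depth zero category of $L$ to $\Rep^{\phi,I}(G)$. For $x$ in the building of $L$ and $\rho$ a representation of $L_x/L_{x,0+}$,
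\begin{equation}\label{DF-formula}
\mathcal{I}_{\phi,I}(\ind_{L_x}^L\rho)\simeq\ind_{K_x}^G(\kappa_x\otimes\rho),
\end{equation}
where $(K_x,\kappa_x)$ is the twisted Heisenberg--Weil representation of Yu's construction. Finally $\sR_G=\prod_\phi\sR_\phi$, and each $\phi$ has an extension over $\Lambda$ normalising a pinning of $\hat G_\phi$. Multiplication by it gives $\sR_\phi\simeq\sR^0_{G_\phi}=\sR^0_L$.

(C) \cite{FS,Sc,CF}. The Fargues--Scholze parameter $\varphi_\pi$ is compatible with twisting, central characters, homomorphisms inducing isomorphisms of adjoint groups, and normalised parabolic induction \cite[Thm.\;I.9.6]{FS}. It preserves depth \cite[Cor.\;1.1.3]{CF}. Suppose that $\pi$ is a depth zero supercuspidal representation attached to the Deligne--Lusztig series of $(S,\theta)$, with $S$ maximally unramified. Then $\varphi_\pi|_{I_F}$ is the restriction of the parameter of $\theta$, through $\hat S\rtimes I_F\subset\hat G\rtimes I_F$ \cite[Thm.\;1.1.1]{CF}. If the centre of $H$ is a torus, $\pi\mapsto\varphi_\pi$ is induced by a homomorphism of $\Lambda$-algebras
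\[\FS:\sR^0_H\longrightarrow\sZ^0_H.\]
Indeed, it is defined over $\Qb$ independently of $\ell$ by \cite{Sc}. It is integral at each $\ell\neq p$ by \cite[Thm.\;VIII.3.6, Sec.\;IX.5]{FS}, since $\pi_1(\hat H)$ is torsion-free.
\end{context}

\begin{context}\label{s-kostant}
{\bf On Kostant slices.}\;--- Let $L$ be a quasi-split group with Whittaker datum $(T,B,e)$ and tame Galois splitting field $E$. Let $\bar U$ be opposite to $U$, and let $\fl(k)$ be the part of $\fl$ of height $k$. Fix $s>0$, put $y=y(s)$, and write $\gr_a\fl=\fl_{y,a}/\fl_{y,a+}$.

Since $p\nmid|W_L|$, the map $\ad\,e:\fl(k)\to\fl(k-1)$ is split injective over $\cO_E$ for $k\geq1$, and surjective for $k\leq0$ \cite{Sp}. By tameness the splittings can be chosen Galois-equivariant. In particular $[e,\fu]$ has a graded Galois-stable complement $\fv$ in $\fb$. Kostant's theorem \cite[Secs.\;3--4]{Ri} gives Galois-equivariant isomorphisms over $\cO_E$
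\begin{equation}\label{kostant}
U\times(e+\fv)\xrightarrow{\;\sim\;}e+\fb,\qquad e+\fv\xrightarrow{\;\sim\;}\ft/\!/W_L .
\end{equation}
The heights in $\fv$ are the $d_i-1$, where the degrees $d_i$ of $W_L$ divide $|W_L|$. If $\varpi_s\in\bar F$ has valuation $s$, then $\varpi_s\mathrm{Ad}(\rho^\vee(\varpi_s))$ fixes $e$ and carries the vectors of depth $\geq-s$ at $y$ to the integral vectors. We call this {\it rescaling}.

Let $\mathcal{C}_s$ be the set of $\Gal$-stable $W_L$-orbits in $\gr_{-s}\ft(F^t)$.

{\bf Lemma.} {\it (a) For $Y\in e+\gr_{-s}\fb$, the map $\ad\,Y$ is injective on each $\gr_a\fu$. The group $\bar U_{y,0}$ acts transitively on $e+\gr_{-s}\fl(\leq-2)$.

(b) The group $U_{y,0}/U_{y,0+}$ acts freely on $e+\gr_{-s}\fb$. Its orbits have representatives $Y_c$ indexed by $c\in\mathcal{C}_s$, with $Y_0=e$. We have $\mathcal{C}_s=\{0\}$ unless $s|W_L|\in\val(E^\times)$.

(c) Let $c\neq0$. There are a twisted Levi subgroup $L_c\subset L$, possibly equal to $L$, a Whittaker datum $(T_c,B_c,e_c)$ for $L_c$ whose ray passes through $y$ at time $s$, and an $L$-generic character $\phi_c:L_c(F)\to\mu_{p^\infty}$ of depth $s$, with the following property. The character $\phi_c$ is represented by a central element $X\in\fl_c$ whose reduction has class $c$, and $Y_c$ is $L_{y,0}$-conjugate to $X+e_c$.}

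{\it Proof.} (a) If $u\in\gr_a\fu$ has lowest nonzero component $u_k$, then the component of $[Y,u]$ of height $k-1$ is $[e,u_k]\neq0$. For transitivity, remove the components of heights $-2,-3,\ldots$ in turn, using the surjectivity of $\ad\,e$.

(b) For irrational $s$ there is nothing to prove. Otherwise, rescale. The first map in (\ref{kostant}) shows that each orbit meets $e+\gr_{-s}\fv$. Its reduction shows that the action is free and that each orbit meets this set once. A vector of height $d_i-1$ and depth $-s$ has valuation $-sd_i$. So $\gr_{-s}\fv=0$ unless $s|W_L|\in\val(E^\times)$, and this condition forces $s$ to lie in the value group of $F^t$. If $s$ lies in that group, the second map in (\ref{kostant}) identifies $\gr_{-s}\fv(F^t)$ with $\gr_{-s}\ft(F^t)/W_L$, and we take Galois invariants. If it does not, both sides are a point.

(c) Choose $\bar X\in c$ such that the roots vanishing on $\bar X$ are those of a standard Levi subgroup $L'$ of $L_{F^t}$. This is possible, and the stabiliser of $\bar X$ in $W_L$ is $W_{L'}$, because $p\nmid|W_L|$ \cite{St2}. The stabiliser of $\bar X$ in $W_L\rtimes\Gal$ therefore defines a semilinear action of $\Gal$ on the centre of $\fl'$. Lift $\bar X$ to an invariant element $X'$ of this centre. The $W_L$-orbit of $X'$ is Galois-stable, so (\ref{kostant}) gives an $F$-rational $Y\in e+\fv_{y,-s}$ with the same invariants as $X'$. Its reduction is $Y_c$.

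Enlarge $E$ so that $\varpi_s$ and $X'$ are defined over it, and let $e'$ be the part of $e$ lying in $\fl'$. By (\ref{kostant}), $Y$ is conjugate to $X'+e$ under $U(E)_{y,0}$. In turn $X'+e$ is conjugate to $X'+e'$ under $L(E)_{y,0}$. Indeed, $e-e'$ lies in the nilradical of the opposite parabolic, on which $\ad(X'+e')$ is invertible over $\cO_E$ after rescaling. So $Y=\mathrm{Ad}(g)(X'+e')$ with $g\in L(E)_{y,0}$.

By uniqueness of the Jordan decomposition, $X=\mathrm{Ad}(g)X'$ and $n=\mathrm{Ad}(g)e'$ are $F$-rational. The centraliser $L_c=gL'g^{-1}$ of $X$ is a twisted Levi subgroup whose building contains $y$. The element $n\in(\fl_c)_{y,-s}$ is regular nilpotent, and so is its reduction. The Borel subgroup of $L_c$ whose Lie algebra contains $n$ is thus defined over $F$. Choose in it a maximal torus $T_c$ whose apartment contains $y$, let $B_c$ be the opposite Borel subgroup, and let $e_c$ be the part of $n$ of height $-1$. As the reduction of $n$ is regular, every component of $e_c$ has depth $-s$. By (a) for $L_c$, the reductions of $X+n$ and $X+e_c$ are conjugate.

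Finally, $X$ defines a character of the $s$th filtration quotient of the torus $L_c/(L_c)_{\mathrm{der}}$. Extend it to a character with values in $\mu_{p^\infty}$ and pull back to get $\phi_c$. The roots outside $L_c$ take values of valuation $-s$ on $X$, and the stabiliser of $\bar X$ is $W_{L'}$. These are Yu's genericity conditions.\qed
\end{context}

\begin{context}\label{s-descent}
{\bf A descent lemma.}\;--- A {\it datum} $\cD$ consists of twisted Levi subgroups $L=G^0\subsetneq\cdots\subsetneq G^d=G$, characters $\phi_i:G^i(F)\to\mu_{p^\infty}$ factoring through the tori $G^i/G^i_{\mathrm{der}}$, and a Whittaker datum $(T,B,e)$ for $L$. For $i<d$ we require $\phi_i$ to be $G^{i+1}$-generic of depth $r_i$, with $0<r_0<\cdots<r_{d-1}$. For $y$ in the building of $L$ put, in the notation of \cite{Yu},
\[N_y=\vec G_{y,(r_0+,\,r_0/2+,\ldots,\,r_{d-1}/2+)},\qquad N_y^\dagger=\vec G_{y,(r_0,\,r_0/2,\ldots,\,r_{d-1}/2)}.\]
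If $d=0$ these groups are trivial, and we set $r_0=\infty$. Let $\hat\phi=\prod\hat\phi_i$ be the character of $L_{y,0}N_y$ from \cite[Sec.\;4]{Yu}. It equals $\prod\phi_i$ on $L_{y,0}$ and comes from a character, over a splitting field, which is trivial on root subgroups. So its definitions at nearby points agree where both apply.

For a smooth $G$-module $V$, the space $V_y:=(V\otimes\hat\phi^{-1})^{N_y}$ is a module for $L_{y,0}/L_{y,r_0+}$. For $0<s\leq r_0$ and $y=y(s)$, put
\[\cQ(\cD,s):=\ind_{L_{y,s}N_y}^G\chi_e\hat\phi,\qquad\text{so that}\qquad\Hom(\cQ(\cD,s),V)=V_y^{L_{y,s},\chi_e}.\]
For $s<r_0$ and $0\neq c\in\mathcal{C}_s$, part (c) of the lemma in Section \ref{s-kostant} gives a new datum $\cD_c$, with Whittaker datum $(T_c,B_c,e_c)$. If $L_c\neq L$ we add $(L_c,\phi_c)$ at the start of the sequence. If $L_c=L$ we multiply $\phi_0$ by $\phi_c$.

{\bf Lemma.} {\it Let $0<s\leq r_0$. For all small $\epsilon>0$,}
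\begin{align}
\cQ(\cD,s-\epsilon)&\approx\cQ(\cD,s),\label{down}\\
\cQ(\cD,s+\epsilon)&\approx\cQ(\cD,s)\oplus\bigoplus_{0\neq c\in\mathcal{C}_s}\cQ(\cD_c,s)\quad\text{\it if }s<r_0.\label{up}
\end{align}

{\it Proof.} Put $y=y(s)$. First let $A$ be a group with $L_{y,s}\subset A\subset L_{y,0+}$, and let $\chi$ be a character of $A$ extending $\chi_Y$. Suppose that $\ad\,Y$ is injective on the image of $A\cap L_{y,a}$ in $\gr_a\fl$ for all $0<a<s$. Then, for every smooth $L_{y,0+}$-module $V'$,
\begin{equation}\label{extend}
V'^{\,L_{y,s},\chi_Y}\neq0\iff V'^{\,A,\chi}\neq0.
\end{equation}
To see this, apply the lemma of Section \ref{s-prelim} to $A\cap L_{y,a+}\subset A\cap L_{y,a}$ and $C=L_{y,s-a}$, for decreasing $a$. The commutator $[c,u]$ lies in $L_{y,s}$, where $\chi$ is given by $\langle Y,[\bar c,\bar u]\rangle=\langle[\bar u,Y],\bar c\rangle$. So the hypotheses of that lemma hold.

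Next let $s'=s\pm\epsilon$, $y'=y(s')$ and $A=L_{y',s'}$. The formula for depths shows that $L_{y,s+}\subset A\subset L_{y,s}$. The image of $A$ in $\gr_s\fl$ is $\gr_s\fu$ for the sign $+$, and $\gr_s\fl(\leq1)$ for the sign $-$. So the extensions of $\chi_e|_A$ to $L_{y,s}$ are the $\chi_Y$ with $Y$ in
\[\mathcal{Y}_+=e+\gr_{-s}\fb,\qquad\text{respectively}\qquad\mathcal{Y}_-=e+\gr_{-s}\fl(\leq-2).\]
We claim that
\begin{equation}\label{move}
V_{y'}^{A,\chi_e}\neq0\iff V_y^{L_{y,s},\chi_Y}\neq0\text{ for some }Y\in\mathcal{Y}_\pm.
\end{equation}
We have $N_y\subset N_{y'}\subset N_y^\dagger$, which gives the implication from left to right.

For the converse, if the sign is $-$ we may take $Y=e$, by part (a) of the lemma in Section \ref{s-kostant}. Put $A'=L_{y,s}N_y$, $C=L_{y,s}N_y^\dagger$ and $\chi=\chi_Y\hat\phi$. The group $C/A'$ is abelian and $C$ fixes $\chi$. The commutator pairing on $C/A'$ is nondegenerate. If $s<r_0$, the fact	or $\chi_Y$ does not affect it, and this is \cite[Lem.\;11.1]{Yu}. If $s=r_0$, the generic element $X_0$ representing $\phi_0$ is replaced by $X_0+e$. This still acts invertibly on the graded pieces of $\mathfrak{g}^1/\fl$, since $e$ is nilpotent and commutes with $X_0$.

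The characters $\chi$ of $A'$ and $\chi_e\hat\phi$ of $AN_{y'}$ agree on the intersection $AN_y$. As $A'$ is central in $C$ modulo $\ker\chi$, they extend to a character of $A'N_{y'}$. By the lemma of Section \ref{s-prelim}, this character occurs in $V$. This proves (\ref{move}).

All elements of $\mathcal{Y}_-$ are conjugate to $e$, so (\ref{move}) gives (\ref{down}). The elements of $\mathcal{Y}_+$ are conjugate under $L_{y,0}$ to $e$ or to the $X+e_c$. Apply (\ref{extend}) to $V_y$, with $Y=X+e_c$, the group $(L_c,L)_{y,(s,s/2+)}$ and the character $\chi_{e_c}\hat\phi_c$. The hypothesis holds because $\ad(X+e_c)$ is invertible on the graded pieces of $\fl/\fl_c$. We obtain
\begin{equation}\label{branch}
V_y^{L_{y,s},\chi_{Y_c}}\neq0\iff\Hom(\cQ(\cD_c,s),V)\neq0,
\end{equation}
and (\ref{up}) follows.\qed
\end{context}

\begin{context}\label{s-reduction}
{\bf Reduction to depth zero.}\;--- Let $\Gamma_\phi$ be the component of $\Gamma_G$ in $\prod_I\Rep^{\phi,I}(G)$.

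{\bf Proposition.} {\it The depth zero component of $\Gamma_G$ is $\Gamma_G^0$. For each wild parameter $\phi$, the module $\Gamma_\phi$ is finitely generated and projective, and lies in a single block $\Rep^{\phi,I}(G)$. The group $L=G_{\phi,I}$ is quasi-split and, for a suitable Whittaker datum of $L$,}
\[\Gamma_\phi\approx\mathcal{I}_{\phi,I}(\Gamma^0_L).\]

Projectivity and finite generation are known (see \cite{DHKM3}), but also come out of the proof.

{\it Proof.} {\bf Step 1: a decomposition of $\Gamma_G$.} For $s>0$, $y=y(s)$ and $Y\in e+\gr_{-s}\fb$, put
\[J(s)=U_{y,0+}G_{y,s},\qquad Q(s,Y)=\ind_{J(s)}^G\psi\chi_Y,\qquad Q(s)=Q(s,e).\]
The group $J(s)$ jumps on a discrete set of values of $s$. For small $\epsilon$ we have $J(s-\epsilon)=J(s)$, $J(s+\epsilon)=U_{y,0}G_{y,s+}$ and $Q(\epsilon)=\Gamma^0_G$.

Let $J'=U_{y,0+}G_{y,s+}$. The space of functions $\ind_{J'}^G\psi$ is the direct sum of the $Q(s,Y)$. Left translation by $U_{y,0}/U_{y,0+}$ permutes these summands freely, by part (b) of the lemma in Section \ref{s-kostant}. Averaging over $U_{y,0}$ against $\psi$ therefore gives an isomorphism
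\[\bigoplus_{c\in\mathcal{C}_s}Q(s,Y_c)\xrightarrow{\;\sim\;}Q(s+\epsilon).\]
So the $Q(s)$ form a direct system with split injective transition maps.

Integration over $U(F)$ against $\psi$ maps the limit to $\Gamma_G$. This map is injective, because the transition maps are averages over compact subgroups which exhaust $U(F)$. Let $\bar B$ be opposite to $B$. Up to a power of $p$, the generator of $Q(s)$ maps to the function which is supported on $U(F)\bar B_{y,s}$ and equal to $1$ on $\bar B_{y,s}$. The groups $\bar B_{y(s),s}$ shrink to $1$, so the image contains all functions supported on the open cell. The translates of that cell cover $U\backslash G$, so the map is onto. Hence
\begin{equation}\label{gamma-sum}
\Gamma_G\simeq\Gamma_G^0\oplus\bigoplus_{s>0}\;\bigoplus_{0\neq c\in\mathcal{C}_s}Q(s,Y_c).
\end{equation}
Let $\cD$ be the datum with $d=0$, trivial character and the given Whittaker datum. By (\ref{extend}), part (a) of the lemma in Section \ref{s-kostant}, and (\ref{branch}), we have $Q(s,Y_c)\approx\cQ(\cD_c,s)$.

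{\bf Step 2: iterating the descent.} For a tame maximal torus $T$, let $\Theta$ be the group of continuous homomorphisms $P_F\to\hat T(\Qb)$. By class field theory, $\Theta$ is the direct limit along norm maps of the character groups of $T(E)_{0+}$, for tame splitting fields $E$. So it is filtered by depth, and
\[\Theta_{\leq s}/\Theta_{<s}\simeq\gr_{-s}\ft(F^t),\]
equivariantly for the Weyl and Galois groups. A finite $p$-subgroup of $\hat G(\Qb)$ normalises a maximal torus, and lies in it because $p\nmid|W_G|$. Thus each wild parameter is a $\Gal$-stable $W_G$-orbit in $\Theta$.

For any datum $\cD$, the character $\prod\phi_i$ of $T(F)$ defines an element $\theta_\cD\in\Theta$ fixed by $W_L$ and $\Gal$. Its $W_G$-orbit is a wild parameter, as one sees by embedding ${}^LT$ in ${}^LG$ with tame $\chi$-data. We claim that, for $0<s\leq r_0$ and small $\epsilon$,
\begin{equation}\label{leaves}
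\cQ(\cD,s)\approx\bigoplus_\theta\cQ(\cD_\theta,\epsilon).
\end{equation}
Here $\theta$ runs over the $\Gal$-stable $W_L$-orbits in $\Theta_{<s}$, and $\cD_\theta$ is a datum for which $\theta_{\cD_\theta}$ is conjugate to $\theta\theta_\cD$.

The set of $s'$ with $\mathcal{C}_{s'}\neq\{0\}$ is discrete and depends only on $L$. We argue by induction on $\dim L$, and then on the number of such $s'$ below $s$. If there are none, then $\theta$ is trivial and the lemma of Section \ref{s-descent} gives the claim. Otherwise let $s'$ be the largest. That lemma gives
\[\cQ(\cD,s)\approx\cQ(\cD,s')\oplus\bigoplus_{0\neq c\in\mathcal{C}_{s'}}\cQ(\cD_c,s'),\]
and the induction hypothesis applies to each term. The first term accounts for the $\theta$ of depth less than $s'$.

Any other stable orbit has depth $s'$, with some leading term $c\neq0$. Identify $T$ with $T_c$ by conjugation over $F^t$; this changes the Galois action by elements of $W_L$. The stabiliser in $W_L$ of the reduction $\bar X$ of $X$ is $W_{L_c}$. So the members of the orbit with leading term $\bar X$ form one $W_{L_c}$-orbit, stable for the Galois action of $T_c$. Dividing by the parameter of $\phi_c$ gives a bijection between the stable $W_L$-orbits with leading term $c$ and the stable $W_{L_c}$-orbits in $\Theta_{<s'}$. This proves (\ref{leaves}).

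The same bijection, applied to (\ref{gamma-sum}), now gives
\begin{equation}\label{all-leaves}
\Gamma_G\approx\bigoplus_\phi\cQ(\cD_\phi,\epsilon),
\end{equation}
with exactly one term for each wild parameter $\phi$, where $\theta_{\cD_\phi}$ represents $\phi$. The summand $Q(s,Y_c)$ accounts for the $\phi$ of depth $s$ and leading term $c$.

{\bf Step 3: comparison with $\mathcal{I}_{\phi,I}$.} Let $L=G^0$ be the first group of $\cD_\phi$. It has a Whittaker datum, so it is quasi-split. By genericity, $\theta_{\cD_\phi}$ is trivial on the coroots of $L$, and has depth $r_i$ on the coroots of $G^{i+1}$ outside $G^i$. Hence $\hat L$ is the centraliser of $\phi$, and $L=G_{\phi,I}$ for the class $I$ of the inclusion of its connected centre. Moreover $(G^i,\phi_i)_i$ is a Howe factorisation of $\phi$, so the groups $N_y$, $N_y^\dagger$ and the character $\hat\phi$ of $L_{y,0+}N_y$ are those used in \cite[Sec.\;2]{DF}. In particular $K_x=L_xN_x^\dagger$. The representation $\kappa_x$ is a tensor product of Heisenberg--Weil representations, twisted by the $\phi_i$ and by a quadratic character.

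Let $x=y(0)$, $y=y(\epsilon)$ and $J=L_{y,\epsilon}=U_{x,0}L_{x,0+}$. For any $V$, we have
\[V^{L_{x,0+}N_x,\hat\phi}=\kappa_x\otimes V',\]
where $V'$ is a module for $L_x/L_{x,0+}$. By (\ref{DF-formula}), $\Hom(\mathcal{I}_{\phi,I}(\Gamma_L^0),V)=V'^{\,J,\psi}$.

The image of $N_y$ in the symplectic space $L_{x,0+}N_x^\dagger/L_{x,0+}N_x$ is the isotropic subspace $\mathsf V^+$ on which $\rho^\vee$ has positive weights. The group $J$ preserves $\mathsf V^+$ and acts trivially on $(\mathsf V^+)^\perp/\mathsf V^+$. By \cite[Thm.\;2.4(b)]{Ge}, it acts on the nonzero free module $\kappa_x^{N_y,\hat\phi}$ through $\hat\phi$ times a quadratic character. As $J$ is pro-$p$ and $p$ is odd, that quadratic character is trivial. Therefore
\[\Hom(\cQ(\cD_\phi,\epsilon),V)=\kappa_x^{N_y,\hat\phi}\otimes V'^{\,J,\psi},\]
and $\cQ(\cD_\phi,\epsilon)\approx\mathcal{I}_{\phi,I}(\Gamma_L^0)$.

With (\ref{all-leaves}), this gives $\Gamma_\phi\approx\mathcal{I}_{\phi,I}(\Gamma^0_L)$. It also shows that $\Gamma_\phi$ is $\Gamma^0_G$ if $\phi$ is trivial, and a summand of a single $Q(s,Y_c)$ otherwise.\qed

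Since $\End(\Gamma_\phi)$ and $\sE_L^0$ are commutative, the proposition identifies them, compatibly with the centre of the block. The main theorem is thus reduced to a statement in depth zero.
\end{context}

\begin{context}\label{s-central}
{\bf On central extensions.}\;--- Let $G$ be any tame group, not necessarily quasi-split. Embed its centre in a tame induced torus $Z$ and push out. We obtain an exact sequence
\[1\longrightarrow G\longrightarrow H\longrightarrow D\longrightarrow1,\]
where $H$ has centre $Z$ and $D$ is a torus. The group $\Xi$ of characters $D(F)/D(F)_{0+}\to\Qb^\times$ acts by twisting on $\Qb\sR^0_H$ and $\Qb\sZ^0_H$, and on $\Qb\sE_H^0$ if $G$ is quasi-split.

{\bf Lemma.} {\it The ring $\sR_G^0$ consists of the $\Xi$-invariant elements of $\sR_H^0$. Each $\Xi$-invariant element of $\sZ_H^0$ defines an element of $\sZ_G^0$. If $G$ is quasi-split, then $\sE_G^0$ consists of the $\Xi$-invariant elements of $\sE_H^0$, compatibly with the action of the centres.}

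{\it Proof.} The group $\mathscr{X}_D$ is the kernel of the homomorphism $\hat D^2\to\hat D$ given by the relation between $\Sigma$ and $\Phi$. This homomorphism is faithfully flat: its image contains $(1-\sigma)\hat D$, and on the quotient $\Fr-q$ is an isogeny. So any point of $\mathscr{X}_G$ lifts to $\mathscr{X}_H$ locally in the flat topology, and $\mathscr{X}_H\to\mathscr{X}_G$ is an $\mathscr{X}_D$-torsor. Hence $\sR_G^0=(\sR_H^0)^{\mathscr{X}_D}$. By flatness, invariance can be tested under $\mathscr{X}_D(\Qb)$, which acts through its quotient $\Xi$.

Let $H^+\subset H(F)$ be the preimage of $D(F)_{0+}$. The centre of $G$ has component group of order prime to $p$, so $Z(F)_{0+}$ maps onto $D(F)_{0+}$. Thus $H^+=G(F)Z(F)_{0+}$ and $H_{y,0+}=G_{y,0+}Z(F)_{0+}$ for all $y$. It follows that $H^+$ and $G(F)$ have the same depth zero modules and Hecke algebras. An element of a depth zero Hecke algebra of $H(F)$ is $\Xi$-invariant exactly when it is supported on $H^+$. This proves the assertion about $\sE^0$. It also shows that an invariant central element preserves the summand $V$ of $\ind_{H^+}^HV$, naturally in $V$, which proves the assertion about $\sZ^0$.\qed

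The map $\FS$ for $H$ commutes with twisting. So it restricts to a homomorphism $\FS:\sR_G^0\to\sZ_G^0$, which induces $\pi\mapsto\varphi_\pi$ by (C). This defines the middle arrow of (\ref{the-map}). If $\sR^0_H\to\sE^0_H$ is an isomorphism, then so is $\sR^0_G\to\sE^0_G$.
\end{context}

\begin{context}\label{s-leading}
{\bf Leading terms.}\;--- From now on, $H$ is quasi-split and its centre $Z$ is an induced torus. Put $W=W_H$ and $\bX=X^*(\hat T)$. An extension of permutation lattices splits, so $T\simeq T_{\mathrm{ad}}\times Z$. Thus $\bX$ has a $\Gal$-stable basis made of lifts of the fundamental weights and of a basis of $X^*(\hat H)$. For a standard Levi subgroup $M$, the lattice $X^*(\hat M)$ is spanned by part of this basis, and the centre of $M$ is again an induced torus.

The coinvariants $\bX_\sigma$ form the character group of the torus $\hat T^\sigma$. Embed them in $\bX_{\mathbb{R}}$ by averaging over $\sigma$. Fix an inner product on $\bX_\mathbb{R}$ invariant under $W\rtimes\Gal$, and let $|\mu|$ be the length of the projection of $\mu$ to the span of the roots. This takes a discrete set of values on $\bX_\sigma$.

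{\bf The ring $\Qb\sR_H^0$.} Restriction to $\hat T\sigma$ gives
\begin{equation}\label{chevalley}
\cO(\hat H\sigma)^{\hat H}\simeq\Lambda[\bX^\sigma]^{W^\sigma}.
\end{equation}
It is injective by density, and the twisted characters of Weyl modules give a unitriangular basis of the target. Let $\sB_H$ be the image of this ring in $\sR^0_H$, as functions of $\Sigma$. Let $\ff$ be the endomorphism $\Sigma\mapsto\Fr^{-1}\Sigma^q\,\Fr$ of $\hat H\sigma$, and let $\mathcal{S}_H$ be the finite set of $\ff$-stable semisimple classes in $\hat H\sigma$ over $\Qb$. Then $\Qb\sB_H$ is the ring of functions on $\mathcal{S}_H$.

Represent $\zeta\in\mathcal{S}_H$ by $t\in\hat T\sigma$. The centraliser $\hat H_t$ is connected, by \cite[Thm.\;8.1]{St1} and the splitting of $\bX$, and has maximal torus $\hat T^\sigma$. The $\Phi$ with $(t,\Phi)\in\mathscr{X}_H$ form a coset $\hat H_t\Phi_t$. We choose $\Phi_t$ to preserve a Borel pair of $\hat H_t$ containing $\hat T^\sigma$. It then acts on $\bX_\sigma$ as $w\Fr$ for some $w\in W^\sigma$. Restriction gives
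\begin{equation}\label{components}
\Qb\sR^0_H\simeq\prod_{\zeta\in\mathcal{S}_H}\cO(\hat H_t\Phi_t)^{\hat H_t}.
\end{equation}
Indeed, the locus where $\Sigma$ is semisimple is closed, so restriction is onto. That locus contains all closed orbits and $\mathscr{X}_H$ is reduced, so restriction is injective.

Each factor in (\ref{components}) is a normal domain. By the Peter--Weyl theorem, it has a basis of twisted characters $\chi_{t,\mu}$. Here $\mu\in\bX_\sigma$ is the highest weight of an irreducible representation of $\hat H_t$ and is fixed by $\Phi_t$, which acts trivially on the highest weight line. The {\it degree} of $f\in\Qb\sR_H^0$ is the largest $|\mu|$ occurring in $f$, with $\deg0=-\infty$.

{\bf Traces.} Let $\cV$ be a perfect complex on the stack $[\hat H\sigma/\hat H]$, with a map $u:\ff^*\cV\to\cV$. At a parameter $(\Sigma,\Phi)$, the element $\Fr^{-1}\Phi\in\hat H$ conjugates $\Sigma$ to $\ff(\Sigma)$. So $u$ induces an endomorphism of the pullback of $\cV$ to $[\mathscr{X}_H/\hat H]$, and has a trace $\mathrm{tr}(u)\in\sR^0_H$. On $\hat H_t\Phi_t$, this trace is a combination of those $\chi_{t,\mu}$ for which $\mu$ is a highest weight in the cohomology of the derived fibre $\cV_t$.

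Let $\bX^+$ be the set of dominant $\Fr$-fixed elements of $\bX_\sigma$. For $\lambda\in\bX^+$, let $M=M_\lambda$ be the standard Levi subgroup such that the roots of $\hat M$ are those orthogonal to $\lambda$. Lift $\lambda$ to a character $\nu$ of $\hat M$, and let $\cL$ be the associated line bundle on $[\hat M\sigma/\hat M]$. Then $\ff^*\cL$ is associated with $\Fr(\nu)$, and $\Fr(\nu)-\nu=(1-\sigma)\nu'$ for some $\nu'\in X^*(\hat M)$. The function $m\sigma\mapsto\nu'(m)$, or its inverse, therefore gives an isomorphism $u_\lambda:\ff^*\cL\to\cL$. Its trace $z_\lambda$ is a unit of $\sR_M^0$. On each factor of (\ref{components}) for $M$, it is a nonzero multiple of the twisted character $\chi^M_{t,\lambda}$.

The torus $A_M=(Z(\hat M)^{\Gal})^\circ$ acts on $\sR^0_M$ by multiplying $\Phi$. Write $f_M\in\Qb\sR^0_M$ for the restriction of $f\in\Qb\sR^0_H$.

{\bf Lemma.} {\it Let $\lambda\in\bX^+$ and $M=M_\lambda$. If $\deg f\leq|\lambda|$, the component of $f_M$ of weight $\lambda|_{A_M}$ is $z_\lambda c_\lambda(f)$, for some $c_\lambda(f)\in\Qb\sB_M$. If $\deg f\leq d$ and $c_\lambda(f)=0$ for all $\lambda\in\bX^+$ with $|\lambda|=d$, then $\deg f<d$.}

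{\it Proof.} Every weight $\mu'$ of a representation of highest weight $\mu$ has $|\mu'|\leq|\mu|$, with equality only for the extremal weights. So $f_M$ is a combination of twisted characters $\chi^M_{t,\mu}$ with $|\mu|\leq|\lambda|$. Such a $\mu$ is fixed by $w\Fr$ for some $w\in W_M$, so its projection orthogonal to the roots of $\hat M$ is $\Gal$-invariant. If $\mu$ and $\lambda$ agree on $A_M$, it follows that $\mu-\lambda$ lies in the span of these roots. Then $|\mu|^2=|\lambda|^2+|\mu-\lambda|^2$, so $\mu=\lambda$. This proves the first assertion.

Suppose that $\chi_{t,\mu}$ occurs in $f$ with $|\mu|=d$. After conjugating $t$, $\Phi_t$ and $\mu$ by $W^\sigma$, we may assume that $\mu=\lambda$ is dominant for $\hat H$. Since $w\Fr(\lambda)=\lambda$ and $\Fr(\lambda)$ is dominant, we get $\lambda\in\bX^+$ and $w\in W_M$. Thus $(t,\Phi_t)$ is a parameter for $M$. No other representation of $\hat H_t$ contributing to $f$ has $\lambda$ as a weight. So the coefficient of $\chi^M_{t,\lambda}$ in $f_M$ is that of $\chi_{t,\lambda}$ in $f$, and $c_\lambda(f)\neq0$.\qed
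\end{context}

\begin{context}\label{s-transfer}
{\bf Functions with a given leading term.}\;--- We keep the notation of Section \ref{s-leading}.

{\bf Lemma.} {\it Let $\lambda\in\bX^+$, $M=M_\lambda$ and $b\in\sB_M$. There is $f\in\sR^0_H$ of degree at most $|\lambda|$ such that $c_\lambda(f)=b$, and $c_{\lambda'}(f)=0$ for all other $\lambda'\in\bX^+$ with $|\lambda'|=|\lambda|$.}

{\it Proof.} Lift $b$ to $\tilde b\in\cO(\hat M\sigma)^{\hat M}$. Let $\hat P$ be the parabolic subgroup with Levi factor $\hat M$ which is opposite to the standard one. The morphism of smooth stacks
\[\pi:[\hat P\sigma/\hat P]\longrightarrow[\hat H\sigma/\hat H]\]
is projective and commutes with $\ff$. Pull $\cL$ and $\tilde bu_\lambda$ back to its source. Then $\cV=R\pi_*\cL$ is perfect, and we let $f\in\sR^0_H$ be the trace of
\[\ff^*R\pi_*\cL\longrightarrow R\pi_*\ff^*\cL\xrightarrow{\;\tilde bu_\lambda\;}R\pi_*\cL.\]

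We determine the longest weights of $\cV_t$. The fibre of $\pi$ over $t$ is the fixed locus $\mathcal{F}$ of $t$ in $\hat H/\hat P$. It is smooth, and is a disjoint union of flag varieties of $\hat H_t$. At a point given by a parabolic subalgebra $\mathfrak{p}$, the cokernel of $d\pi$ is
\[\hat{\mathfrak{h}}/(\mathfrak{p}+(1-t)\hat{\mathfrak{h}})=\hat{\mathfrak{h}}^t/\mathfrak{p}^t,\]
which is the tangent space of $\mathcal{F}$. By the excess intersection formula, the cohomology of $\cV_t$ is the abutment of an $\hat H_t$-equivariant spectral sequence with terms $H^j(\mathcal{F},\Omega^i\otimes\cL)$.

The points of $\mathcal{F}$ fixed by $\hat T^\sigma$ are indexed by $W^\sigma/W_M^\sigma$, and the weights of $\cL$ at these points are the elements of $W^\sigma\lambda$. Fix a component of $\mathcal{F}$. On it $\cL$ is ample, and its sections form an irreducible representation with highest weight some $\lambda_1\in W^\sigma\lambda$. Let $\rho$ be the half-sum of the positive roots of $\hat H_t$. By Bott's theorem, every highest weight $\mu$ in $H^j(\Omega^i\otimes\cL)$ satisfies
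\[\mu+\rho=w(\lambda_1+\rho-\beta),\]
where $w$ is in the Weyl group of $\hat H_t$ and $\beta$ is a sum of $i$ distinct positive roots not orthogonal to $\lambda_1$. Since $\rho-\beta$ is a weight of the representation of highest weight $\rho$, we get $\mu\leq w\lambda_1\leq\lambda_1$. If $\mu=\lambda_1$, then $w$ fixes $\lambda_1$ and $\beta=\rho-w^{-1}\rho$. So $\beta$ is orthogonal to $\lambda_1$, which forces $i=0$ and then $j=0$. In all other cases $|\mu|<|\lambda|$.

Thus all weights $\mu$ in the cohomology of $\cV_t$ have $|\mu|\leq|\lambda|$. Those with $|\mu|=|\lambda|$ are the elements of $W^\sigma\lambda$, each occurring once, in $H^0(\mathcal{F},\cL)$. In particular $\deg f\leq|\lambda|$.

Let $\lambda'\in\bX^+$ have $|\lambda'|=|\lambda|$, and choose $(t,\Phi_t)$ as in Section \ref{s-leading} for the group $M_{\lambda'}$. Adding a root of $\hat M_{\lambda'}$ to $\lambda'$ increases its length, so every vector of weight $\lambda'$ is a highest weight vector for $(\hat M_{\lambda'})_t$. The value of $z_{\lambda'}c_{\lambda'}(f)$ at $(t,\Phi_t)$ is therefore the trace of our endomorphism on the $\lambda'$-weight space. This space is zero unless $\lambda'=\lambda$. If $\lambda'=\lambda$, evaluation at the base point of $\hat H/\hat P$ identifies it with the fibre of $\cL$. The base point is fixed by $t$ and $\Phi_t$, and the endomorphism acts on that fibre by $b(t)z_\lambda(t,\Phi_t)$. Hence $c_\lambda(f)=b$.\qed
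\end{context}

\begin{context}\label{s-induced}
{\bf The case of an induced centre.}\;--- Let $\sH$ be the reductive quotient of $H$ at $x$. Over $\overline{\mathbb{F}}_q$, it is the identity component of the fixed group of the pinned automorphism $\sigma$ of the split form of $H$. So its cocharacter lattice is $\bX^\sigma$ and its Weyl group is $W^\sigma$. Its simple roots are the restrictions of those of $H$, and form part of a basis of the character lattice. Hence $\sH$ has connected centre, and its dual $\sH^*$ has simply connected derived group.

The semisimple classes of $\sH^*(\mathbb{F}_q)$ are identified with $\mathcal{S}_H$: both are the points of $\Hom(\bX^\sigma,\Qb^\times)/W^\sigma$ fixed by $q\Fr$. We normalise this identification by $\sigma$ and local class field theory. Let $\Gamma_\sH$ be the Gelfand--Graev representation of $\sH(\mathbb{F}_q)$ over $\Lambda$. Then $\Gamma_H^0=\ind_{H_{x,0}}^H\Gamma_\sH$. By \cite[Sec.\;10]{DL}, $\Qb\Gamma_\sH=\bigoplus_{\zeta\in\mathcal{S}_H}\gamma_\zeta$, with $\gamma_\zeta$ irreducible in the series $\zeta$.

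{\bf Lemma.} {\it The map $\FS:\Qb\sR^0_H\to\Qb\sE^0_H$ is an isomorphism, and $b\in\Qb\sB_H$ acts on $\ind_{H_{x,0}}^H\gamma_\zeta$ by $b(\zeta)$.}

{\it Proof.} Call $\zeta$ {\it elliptic} if every $\Phi_t$-fixed element of $\bX_\sigma$ is central. Then $\hat H_t=\hat T^\sigma$, since the sum of its positive roots is fixed, and every parameter over $\zeta$ is irreducible. These parameters form one orbit under $A_H$. If $\zeta$ is not elliptic, every semisimple parameter over it is conjugate into $\hat T^\sigma\Phi_t$, and so factors through a proper Levi subgroup, as in the proof of the lemma in Section \ref{s-leading}. Thus $\zeta$ is elliptic exactly when it does not come from $\mathcal{S}_M$ for a proper standard Levi subgroup $M$. Harish-Chandra restriction preserves Gelfand--Graev representations and is compatible with series, so this is also the condition for $\gamma_\zeta$ to be cuspidal.

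As $T_{\mathrm{ad}}$ is induced and $x$ is special, the stabiliser of $x$ in the reduced building is $Z(F)H_{x,0}$. By \cite[Sec.\;6]{MP}, the supercuspidal quotients of $\Qb\Gamma^0_H$ are the representations induced from extensions to $Z(F)H_{x,0}$ of the $\gamma_\zeta$, with $\zeta$ elliptic. For fixed $\zeta$, they form one orbit under unramified twists and are distinguished by their central characters. By (C), their parameters lie over $\zeta$. Compatibility with twists and central characters now shows that $\pi\mapsto\varphi_\pi$ is a bijection from these supercuspidal quotients to the irreducible tame parameters. The same holds for each standard Levi subgroup.

For general $\zeta$, the cuspidal support of $\gamma_\zeta$ is some $\gamma_{\zeta_M}$, with $\zeta_M\in\mathcal{S}_M$ elliptic and mapping to $\zeta$. By \cite[Sec.\;6]{MP}, $\ind_{H_{x,0}}^H\gamma_\zeta$ lies in the single Bernstein block determined by $\zeta_M$, and by (C) the parameters of that block lie over $\zeta$. This proves the second assertion. With (A), it also shows that $\FS$ induces a bijection on connected components, and that all components are irreducible normal varieties.

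By Zariski's main theorem, it remains to check that $\FS$ is bijective on points. By (A), the points of $\Qb\sE_H^0$ are the conjugacy classes of pairs $(M,\pi)$, with $M$ standard and $\pi$ a supercuspidal quotient of $\Qb\Gamma^0_M$. The points of $\Qb\sR^0_H$ are the classes of pairs $(M,\varphi)$, with $\varphi$ an irreducible tame parameter of $M$, under the relative Weyl group \cite[Sec.\;3]{Bo}. That group has representatives in $H_{x,0}$. They preserve the supercuspidal quotients in question, because a finite reductive group with connected centre has only one Gelfand--Graev representation. The bijections above commute with their action by (C), and the lemma follows.\qed

We identify $\Qb\sR^0_H$ with $\Qb\sE^0_H$, so that $\sR_H^0\subset\sE_H^0$. Inside the ring of functions on $\mathcal{S}_H$, the second assertion of the lemma gives
\[\sB_H\subset\Qb\sB_H\cap\sE_H^0=\End(\Gamma_\sH).\]
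Now $\sB_H$ is the $\Lambda$-span of the Brauer characters of $\sH^*(\mathbb{F}_q)$, by (\ref{chevalley}) and \cite[Thm.\;3.13]{Li}. By \cite[Prop.\;2.2]{Li}, this lattice and $\End(\Gamma_\sH)$ are self-dual for the same symmetrizing form; see \cite[Sec.\;1]{LS}. Two nested self-dual lattices coincide, so
\begin{equation}\label{finite}
\Qb\sB_H\cap\sE^0_H=\sB_H .
\end{equation}

{\bf Proposition.} {\it We have $\sR^0_H=\sE^0_H$.}

{\it Proof.} Let $h\in\sE_H^0$ have degree $d\geq0$. Take $\lambda\in\bX^+$ with $|\lambda|=d$, and put $M=M_\lambda$. By (C), $h$ acts on the Jacquet module $r_{\bar P}(\Qb\Gamma_H^0)$ through $h_M$. It preserves the lattice $r_{\bar P}\Gamma_H^0$, which is $\Gamma_M^0$ by (A) and Section \ref{s-reduction}. So $h_M\in\sE_M^0$.

The torus $A_M$ acts on $\Qb\sE^0_M$ by unramified twisting. The components of an element of this Hecke algebra under $A_M$ are obtained by restricting its support, so they are integral if the element is. Hence $z_\lambda c_\lambda(h)\in\sE^0_M$. As $z_\lambda$ is a unit of $\sR^0_M\subset\sE^0_M$, we get $c_\lambda(h)\in\Qb\sB_M\cap\sE_M^0$. By (\ref{finite}) for $M$, we have $c_\lambda(h)\in\sB_M$.

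Only finitely many of the $c_\lambda(h)$ with $|\lambda|=d$ are nonzero. By Section \ref{s-transfer}, there is $f\in\sR_H^0$ of degree at most $d$ with $c_\lambda(f)=c_\lambda(h)$ for all such $\lambda$. By Section \ref{s-leading}, $h-f\in\sE^0_H$ has degree less than $d$. The possible degrees form a discrete set, so after finitely many steps we reach $0$.\qed

{\bf End of proof of the main theorem.} By the proposition and Section \ref{s-central}, $\FS:\sR^0_L\to\sE^0_L$ is an isomorphism for every quasi-split tame group $L$ and every Whittaker datum. Fix a wild parameter $\phi$, and let $L=G_{\phi,I}$ be given by the proposition in Section \ref{s-reduction}. The action of $\sR_\phi$ on $\Gamma_\phi$ through (\ref{the-map}) is the composite of isomorphisms
\[\sR_\phi\simeq\sR^0_L\simeq\sE^0_L\simeq\End(\Gamma_\phi).\]
Taking the product over $\phi$ gives $\sR_G\simeq\sE_G$.\qed

{\bf Proof of Corollary 1.} As $\Gamma_\phi$ is finitely generated and projective, the irreducible quotients of $\overline{\mathbb{F}}_\ell\Gamma_\phi$ correspond to the simple modules over its endomorphism ring, which is $\overline{\mathbb{F}}_\ell\sR_\phi$. These correspond to the closed $\hat G$-orbits of parameters over $\overline{\mathbb{F}}_\ell$ lying over $\phi$, that is, to the semisimple ones.\qed

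{\bf Proof of Corollary 2.} Let $R$ be the product of the finitely many rings $\Zb_\ell\sR_\phi$ with $\phi$ of depth at most $r$. The main theorem identifies $R$ with the depth $\leq r$ factor of the endomorphism ring, and shows that the centre maps onto it. The Fargues--Scholze homomorphism preserves depth, so it becomes an endomorphism $\alpha$ of $R$. It is finite, because the centre in bounded depth is finite over the excursion algebra \cite{DHKM2}.

Both $R$ and $\alpha$ descend to the ring of integers of a finite extension of $\mathbb{Q}_\ell$. So we may assume that $R$ is reduced, flat and of finite type over such a ring. By hypothesis $\alpha$ is an automorphism of $R[1/\ell]$. The rings
\[R\subset\alpha^{-1}(R)\subset\alpha^{-2}(R)\subset\cdots\]
lie in the integral closure of $R$ in $R[1/\ell]$, which is a finite $R$-module. The chain is therefore eventually constant, and so $\alpha(R)=R$.\qed
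\end{context}

\begin{thebibliography}{DHKM3}
\bibitem[AFV]{AFV} J.\;Adler, J.\;Fintzen and S.\;Varma, {\it On Kostant sections and topological nilpotence}, J.\;London Math.\;Soc.\;97 (2018)
\bibitem[AdRo]{AR} J.\;Adler and A.\;Roche, {\it An intertwining result for $p$-adic groups}, Canad.\;J.\;Math.\;52 (2000)
\bibitem[Bo]{Bo} A.\;Borel, {\it Automorphic $L$-functions}, Proc.\;Sympos.\;Pure Math.\;33, part 2 (1979)
\bibitem[BuHe]{BH} C.\;Bushnell and G.\;Henniart, {\it Generalized Whittaker models and the Bernstein center}, Amer.\;J.\;Math.\;125 (2003)
\bibitem[CoFe]{CF} S.\;Cotner and T.\;Feng, {\it Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387
\bibitem[DaFi]{DF} J.-F.\;Dat and J.\;Fintzen, {\it Parametrization and reduction to depth zero of $\Zb[\frac1p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333
\bibitem[DHKM1]{DHKM1} J.-F.\;Dat, D.\;Helm, R.\;Kurinczuk and G.\;Moss, {\it Moduli of Langlands parameters}, J.\;Eur.\;Math.\;Soc.\;27 (2025)
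\bibitem[DHKM2]{DHKM2} J.-F.\;Dat, D.\;Helm, R.\;Kurinczuk and G.\;Moss, {\it Finiteness for Hecke algebras of $p$-adic groups}, J.\;Amer.\;Math.\;Soc.\;37 (2024)
\bibitem[DHKM3]{DHKM3} J.-F.\;Dat, D.\;Helm, R.\;Kurinczuk and G.\;Moss, {\it Local Langlands in families: the banal case}, arXiv:2406.09283
\bibitem[DeRe]{DR} S.\;DeBacker and M.\;Reeder, {\it On some generic very cuspidal representations}, Compos.\;Math.\;146 (2010)
\bibitem[DeLu]{DL} P.\;Deligne and G.\;Lusztig, {\it Representations of reductive groups over finite fields}, Ann.\;Math.\;103 (1976)
\bibitem[EmHe]{EH} M.\;Emerton and D.\;Helm, {\it The local Langlands correspondence for $\mathrm{GL}_n$ in families}, Ann.\;Sci.\;\'Ec.\;Norm.\;Sup\'er.\;47 (2014)
\bibitem[Et]{Et} A.\;Eteve, {\it Free monodromic Hecke categories and their categorical traces}, preprint (2024)
\bibitem[FaSc]{FS} L.\;Fargues and P.\;Scholze, {\it Geometrization of the local Langlands correspondence}, arXiv:2102.13459
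\bibitem[Ge]{Ge} P.\;G\'erardin, {\it Weil representations associated to finite fields}, J.\;Alg.\;46 (1977)
\bibitem[HeMo]{HM} D.\;Helm and G.\;Moss, {\it Converse theorems and the local Langlands correspondence in families}, Invent.\;Math.\;214 (2018)
\bibitem[HSX]{HSX} D.\;Helm, M.\;Solleveld and Y.\;Xu, {\it A generic categorical local Langlands correspondence for quasi-split reductive groups}, arXiv:2606.10149
\bibitem[Li]{Li} T.-J.\;Li, {\it On endomorphism algebras of Gelfand--Graev representations}, Represent.\;Theory 27 (2023)
\bibitem[LiSh]{LS} T.-J.\;Li and J.\;Shotton, {\it On endomorphism algebras of Gelfand--Graev representations II}, Bull.\;London Math.\;Soc.\;55 (2023)
\bibitem[MoPr]{MP} A.\;Moy and G.\;Prasad, {\it Jacquet functors and unrefined minimal $K$-types}, Comment.\;Math.\;Helv.\;71 (1996)
\bibitem[Ri]{Ri} S.\;Riche, {\it Kostant section, universal centralizer, and a modular derived Satake equivalence}, Math.\;Z.\;286 (2017)
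\bibitem[Ro]{Ro} F.\;Rodier, {\it Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math.\;466 (1975)
\bibitem[Sc]{Sc} P.\;Scholze, {\it Geometrization of the local Langlands correspondence, motivically}, preprint (2025)
\bibitem[Sp]{Sp} T.\;A.\;Springer, {\it Some arithmetical results on semi-simple Lie algebras}, Publ.\;Math.\;I.H.\'E.S.\;30 (1966)
\bibitem[St1]{St1} R.\;Steinberg, {\it Endomorphisms of linear algebraic groups}, Mem.\;Amer.\;Math.\;Soc.\;80 (1968)
\bibitem[St2]{St2} R.\;Steinberg, {\it Torsion in reductive groups}, Adv.\;Math.\;15 (1975)
\bibitem[Yu]{Yu} J.-K.\;Yu, {\it Construction of tame supercuspidal representations}, J.\;Amer.\;Math.\;Soc.\;14 (2001)
\bibitem[Zh]{Zhu} X.\;Zhu, {\it Tame categorical local Langlands correspondence}, arXiv:2504.07482
\end{thebibliography}
\end{document}
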